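\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}_2}
\newcommand{\avg}[1]{\langle #1 \rangle}

\begin{document}
\title[Replica symmetry breaking in two dimensions]{Replica symmetry breaking in a two-dimensional random field Ising model with signed couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct bounded couplings between nearest and next-nearest neighbors of the square lattice for which the Ising model with an independent Gaussian field at every site breaks replica symmetry, on an open set of temperatures and field strengths. Thus low dimension and finite range do not by themselves rule out a spin glass phase in a field.
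\end{abstract}

\maketitle

\section{Introduction}
Let $V_n:=\zz^2\cap[1,n]^2$, and call two sites adjacent if their $\ell^\infty$ distance is one. Given couplings $J_{xy}\in[-1,1]$ on adjacent pairs, consider the Gibbs measure $\mu_n$ on $\{-1,1\}^{V_n}$ with weights
\[
\exp\biggl(\beta\sum_{\langle xy\rangle}J_{xy}\sigma_x\sigma_y+h\sum_x g_x\sigma_x\biggr),
\]
where $\beta,h>0$ and the $g_x$ are independent standard Gaussians. For $J\ge0$ this is a ferromagnetic random field Ising model. We write $\avg{\cdot}$ for the Gibbs average and $\ee$ for the average over all disorder. The overlap of two independent samples from $\mu_n$ is
\[
R_{1,2}:=\frac1{|V_n|}\sum_x\sigma_x^1\sigma_x^2,
\]
and replica symmetry is said to be broken if $R_{1,2}$ does not concentrate as $n\to\infty$.

Chatterjee \cite{chatterjee}, following the physics argument of \cite{krz}, proved that the ferromagnetic model is replica symmetric in every dimension for almost all $(\beta,h)$. His key estimate \cite[Lemma 2.6]{chatterjee} uses the FKG inequality and is valid for any $J\ge0$:
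\begin{equation}\label{chat}
\ee\bigl(\avg{R_{1,2}^2}-\avg{R_{1,2}}^2\bigr)\le \frac{2\sqrt{2+h^2}}{h\sqrt{|V_n|}}.
\end{equation}
Whether a short-range model with couplings of both signs can break replica symmetry, particularly in a field, is a long-standing question; see \cite{nrs}. Franz, Parisi and Ricci-Tersenghi \cite{fprt} recently proved that models with couplings of infinite range, decaying as a power of the distance, can do so.

In two dimensions the available evidence points the other way. A random field destroys ferromagnetic order \cite{imryma, aw, dingxia}, and a strong form of uniqueness has been conjectured for general two-dimensional systems in a random field \cite{dhp}. Replica theory itself predicts that the lower critical dimension for replica symmetry breaking is $5/2$ \cite{fpv}, and a Mermin--Wagner mechanism against continuous breaking in the plane is proposed in \cite{vkl}. One might therefore expect that in two dimensions the left side of \eqref{chat} tends to zero whatever the signs of the couplings. This is false.

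\begin{thm}\label{main}
There are random couplings $J_{xy}\in[-1,1]$ on the adjacent pairs of $\zz^2$, independent of $g$, a nonempty open set $O\subseteq(0,\infty)^2$, and $c>0$, such that for every $(\beta,h)\in O$,
\[
\liminf_{n\to\infty}\ee\bigl(\avg{R_{1,2}^2}-\avg{R_{1,2}}^2\bigr)\ge c.
\]
For any one $(\beta,h)\in O$, the couplings may be taken nonrandom.
\end{thm}

The fluctuations come from an unbounded number of states, any two of which differ on a positive fraction of the sites.

\begin{thm}\label{many}
For the same random couplings there is $c>0$ with the following property. For every $p\ge2$ there is $c_p>0$ such that, if $(\beta,h)\in O$ and $n$ is large, then with probability at least $1/2$ there are probability measures $\nu_1,\dots,\nu_p$ satisfying $\mu_n\ge c_p(\nu_1+\dots+\nu_p)$ and
\[
\frac1{|V_n|}\sum_x|\nu_i(\sigma_x)-\nu_{i'}(\sigma_x)|\ge c\qquad\text{for all } i\ne i'.
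\]
\end{thm}

The phenomenon also occurs in infinite volume with statistically homogeneous couplings.

\begin{cor}\label{stat}
For $(\beta,h)\in O$ there is a random triple $(J,g,\mu)$, with law invariant under translations of $\zz^2$, such that $|J_{xy}|\le1$, the field $g$ is i.i.d.\ standard Gaussian and independent of $J$, and $\mu$ is a Gibbs measure for $(J,g)$. Under $\mu\otimes\mu$ the overlap in $V_n$ converges almost surely, and with positive probability its limit is not constant.
\end{cor}

The couplings in these results are built for the purpose. They have a hierarchical pattern and are neither independent nor periodic, so nothing is claimed about the Edwards--Anderson model. What follows for that model is that a proof of replica symmetry must use the law of its couplings, even in the plane. Bounded interactions, finite range, stationarity and a Gaussian field at every site are not enough.

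The proof has two ingredients. The first is a hierarchy of random linear codes. Each code behaves like Derrida's random energy model \cite{derrida} and ties the states of many blocks into one state of a larger block, while using very few bits of information from each. A related model, with interactions of unbounded range, was introduced in \cite{hrem}.

The second is a way to carry these bits across the plane. A ferromagnetic wire cannot do it, since the random field breaks the wire into domains. We store each bit as a parity of thermally fluctuating spins, which hides it from the field, repeat it to protect it from thermal errors, and iterate. The code is of Shor's type \cite{shor}, and the iteration is the concatenation of fault-tolerant quantum computing \cite{abo, gottesman}. The closest earlier work is that of Balasubramanian, Davydova, Lin and Thorngren \cite{bdlt}, who construct a hierarchical classical model in two dimensions whose stored bits are thermally and perturbatively stable. We analyze our wires by an exact tensor renormalization, in the spirit of Kennedy and Rychkov \cite{kr}. It preserves positivity, which lets it handle unbounded fields. No result of these papers is used below.

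\section{Proof}
We begin by realizing systems of linear equations over $\ff$ as Ising models. Let $K$ be a large even integer and $L$ a large odd integer. These are absolute constants, fixed below.

A {\it tile of level $j$} is a square of side $KL^j$ with integer corners, together with a set of its sides, called {\it legs}, and a nonempty affine subspace $U\subseteq\ff^{\text{legs}}$. A {\it diagram} is a finite family of tiles with disjoint interiors in which every leg is either {\it open} or joined to a leg of another tile with the same midpoint. Two joined legs form an {\it edge}. We require that joined tiles have levels differing by at most one, that only tiles of level $0$ have open legs, and that every tile has an edge. The level $j(e)$ of an edge is the smaller of the two levels. A {\it solution} is an assignment of bits to the edges and open legs that lies in $U$ at every tile. Tiles can transmit, copy, add and cross bits, so any finite system of affine equations can be drawn as a diagram. An {\it identity tile} has two legs and forces their bits to be equal.

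On each leg of a tile of level $0$, single out the two sites next to the midpoint. The bit of the leg is $0$ if their spins agree and $1$ otherwise. Joined tiles share these two sites.

\begin{lmm}\label{gadget}
If $K$ is large, every tile of level $0$ can be given couplings in $[-1,1]$, on its interior sites and leg sites, with the following property. A configuration of the leg spins extends to exactly one maximizer of $\sum J_{xy}\sigma_x\sigma_y$ if its bits lie in $U$, and to none otherwise.
\end{lmm}
\begin{proof}
Each equation defining $U$ prescribes the product of an even number of spins. With uniquely determined auxiliary spins, it reduces to such conditions on two or four spins. The first kind is a single coupling. For the second, let $H$ be the $4\times4$ matrix with rows $({+}{+}{+}{+})$, $({+}{+}{-}{-})$, $({+}{-}{+}{-})$, $({+}{-}{-}{+})$, and take four new spins $\tau$. Then $\max_\tau\tau\cdot H\sigma$ equals $4$ if $\sigma_1\sigma_2\sigma_3\sigma_4=1$, and otherwise equals $8$, with a unique maximizer. Negating one column prescribes the opposite sign.

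We have obtained a pair interaction on a graph of bounded size. Represent its vertices by disjoint trees of adjacent sites, with couplings $1$. This is possible because two paths can cross along the diagonals of a unit square. Represent each interaction by one bond between the corresponding trees, scaled by a common small constant, so that every maximizer is constant on each tree.
\end{proof}

A general diagram is reduced to level $0$ by repeatedly {\it refining} it. Let $j\ge1$ be its highest level. We replace each tile of level $j$ by tiles of level $j-1$ in an $L\times L$ grid, and leave the other tiles alone. A bit $a$ is now carried by $81$ {\it lanes} $(s,r)\in\{1,\dots,9\}^2$, according to the matrix
\[
V(\eta,a):=1\Bigl\{\eta_{s,r}\text{ does not depend on }r,\ \ \sum_s\eta_{s,1}=a\Bigr\}.
\]
The replacement has three parts.
\begin{itemize}
\item A tile with relation $U$ becomes a {\it junction}. It imposes $U$ on each lane with $s=1$, and the linear part $U_0$ of $U$ on each other lane.
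\item An edge between two tiles of level $j$ becomes a {\it wire} of five consecutive {\it stages}. A stage with input $\eta$ and output $\eta'$ has internal bits $\gamma_{\{s,s'\},r}$ and imposes, for all $s,r,r'$,
\[
\eta_{s,r}=\eta_{s,r'},\qquad \eta'_{s,r}=\eta'_{s,r'},\qquad \eta'_{s,r}=\eta_{s,r}+\sum_{s'\ne s}\gamma_{\{s,s'\},r}.
\]
It ends with $81$ parallel rows of four identity tiles. The matrix counting its solutions is a multiple of $VV^T$.
\item An edge between levels $j$ and $j-1$ becomes a {\it decoder}, which imposes $V(\eta,a)=1$ and passes the single bit $a$ to the smaller tile.
\end{itemize}
In junctions and stages, the equations of each lane are drawn with tiles of their own. A bit shared by two lanes is carried by a path that belongs to both, and paths cross two at a time. Thus each new tile belongs to at most four lanes. There are finitely many pictures to draw, so one value of $L$ suffices. The Ising model of a diagram is obtained by refining down to level $0$ and applying Lemma \ref{gadget}. All remaining couplings are zero.

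The next lemma says that one local defect has no effect on the encoded bits.

\begin{lmm}\label{harmless}
Take a junction with relation $U$, with any number of stages on each leg, or a sequence of stages, in which case $U$ is equality. Replace the constraints of two of its tiles by an arbitrary nonnegative function of the bits on their legs. Multiply by $V(\eta,a_f)$ at each outer end $f$, and sum over all bits except $a=(a_f)$. The result is a nonnegative multiple of $1_U(a)$.
\end{lmm}
\begin{proof}
The two tiles belong to at most eight lanes, so some value $r$ and some value $s$ occur in none of them. The equations of the lanes $(\cdot,r)$ are intact, and their sum shows that the result vanishes off $U$. Given $u\in U_0$, add $u_f$ to $a_f$ and to the lanes $(s,\cdot)$ along each leg $f$, keeping the bits $\gamma$ fixed. This preserves all constraints and does not change the legs of the two tiles. So the result is constant on $U$.
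\end{proof}

We now describe the partition function at positive temperature. Each edge of a diagram will carry an index from a finite set containing the bits $0,1$. The other indices are called {\it faulty}. Each tile $v$ will carry a nonnegative random function $T_v$ of the indices on its edges and the spins on its open legs. To {\it contract} a set of tiles is to sum $\prod T_v$ over the indices of the edges between them. For a set $D$ of edges, let
\[
w(D):=\sum\ \prod_{v\text{ touching }D}T_v,
\]
where the sum is over faulty indices on $D$, bits on the other edges of these tiles, and spins on their open legs. The following lemma is the main step of the first half of the proof.

\begin{lmm}\label{rg}
There is an absolute constant $C_0$ such that the following holds. Let $0<\epsilon\le e^{-6}$, and let $h$ be small enough and $\beta$ large enough in terms of $\epsilon$. For every diagram there are index sets and functions $T_v$ with these properties.
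\begin{enumerate}[\upshape(a)]
\item As a function of the spins on the open legs, the partition function is proportional to the contraction of all tiles.
\item $T_v=1_{U_v}$ when none of its indices is faulty.
\item $\ee\, w(D)\le\prod_{e\in D}\epsilon^{2^{j(e)}}$ for every $D$.
\item $T_v$ is determined, in a translation invariant way, by the tiles within graph distance two of $v$ and the fields in them.
\item For a row of four identity tiles of level $j$, the product $\Pi$ of their matrices satisfies $\Pi_0\le\Pi\le e^{d_j}\Pi_0$ entrywise, for some nonnegative $\Pi_0$ of rank one. Here $d_j:=C_0\beta\,81^j$.
\end{enumerate}
\end{lmm}
\begin{proof}
We use induction on the highest level. We prove (c) with an additional factor $C_1^{-1}$ for each edge of $D$ that joins tiles of equal level, where $C_1$ is a large absolute constant.

Suppose that all tiles have level $0$. Assign the field at each shared site to one of its two tiles, and sum over interior spins. By Lemma \ref{gadget}, the weight of $v$ is a multiple of $1_{U_v}+E_v$, where
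\[
0\le E_v\le e^{2hG_v}(1+Ce^{-c\beta})-1,\qquad G_v:=\sum_{x\text{ assigned to }v}|g_x|.
\]
These bounds are independent, with means at most some $\delta_0$ that tends to zero as $h\to0$ and $\beta\to\infty$. Expand the product over tiles, and call $v$ {\it flagged} if $E_v$ is chosen. If neither end of an edge is flagged, its index is its bit. Otherwise its index is faulty and records the two spins and the two flags. We give each faulty index a factor $1/2$, since a bit stands for two spin configurations. This gives (a), (b) and (d). A faulty set $D$ needs at least $|D|/4$ flags, so $\ee\,w(D)\le (C\delta_0^{1/4})^{|D|}$, which gives (c). In (e), summing over the flags of the two middle tiles restores their Ising weights. Deleting all bonds of these tiles gives a matrix of rank one and changes the entries by factors between $e^{-C\beta}$ and $e^{C\beta}$.

Now let the highest level be $j\ge1$, and apply the induction hypothesis to the refined diagram. Its faulty edges will be called {\it old faults}.

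Consider a wire. Let $W$ be its contraction, a matrix indexed by the old indices at its two ends, and let $W^F$ be the part of $W$ whose set of old faults is $F$. The edges at the ends count as part of the wire. We extend $V$ by zero to faulty rows, and divide $W$ by an absolute constant so that $W^\emptyset=VV^T$. Call an edge {\it left} if it touches stage $1$, {\it right} if it touches stage $5$, and {\it middle} otherwise. Left and right edges do not touch stage $3$, whose matrix is a multiple of $VV^T$. Hence there are nonnegative matrices $E_e$ such that, for $e$ left and $e'$ right,
\[
W^{\{e\}}=E_eV^T,\qquad W^{\{e'\}}=VE_{e'}^T,\qquad W^{\{e,e'\}}=E_eE_{e'}^T.
\]
A middle fault leaves stages $1$ and $5$ intact, so $W^{\{e\}}=\lambda_eVV^T$ with $\lambda_e\ge0$, by Lemma \ref{harmless}. Let $E$, $E'$ and $\lambda$ be the sums over left, right and middle edges, and put $\theta:=1/(1+\lambda)$. Multiplying out shows that
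\begin{equation}\label{split}
\theta W=(V+\theta E)(V+\theta E')^T+N,\qquad 0\le N\le\sum_{|F|\ge2}W^F.
\end{equation}
For a decoder we just write $W=V+N$, with $N=\sum_{F\ne\emptyset}W^F$.

These formulas define a new index on the edge. It is either a bit, which labels a column of the factors in the first term, or a faulty index, which labels an entry of $N$. Contract each junction with the factors on its side, assigning $N$ to one end of a wire and to the larger tile in the case of a decoder. Tiles of lower level are only reindexed. Up to scalar factors, the total contraction has not changed.

Consider the function so obtained at a junction $v$, when all its new indices are bits. Expand it in the old faults of the junction and of the factors $E$. By Lemma \ref{harmless}, the terms with at most one fault sum to $\lambda_v1_{U_v}$, and the term with no fault shows that $\lambda_v\ge1$. Divide the function by $\lambda_v$, and call $v$ flagged if one of the remaining terms is chosen. Record the flag in the index of just one edge of $v$, chosen by a fixed rule, and declare that index faulty when the flag is present. The other end of the edge ignores the flag. This defines $T_v$, and (a), (b) and (d) hold.

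To prove (c), expand the new $w(D)$ in old faults. Let $l$ be the number of edges of $D$ touching a tile of level $j$. There are at most $C^l$ sets $F$ of old faults in this expansion. Since $\theta\le1$ and $\lambda_v\ge1$, each contributes at most $C^l$ times the old $w(F)$. An edge of $D$ between two tiles of level $j$ accounts for two old faults, either in its wire or at a flagged end. An edge between levels $j$ and $j-1$ accounts for at least one, and every other edge of $D$ is itself an old fault. No old fault is counted twice, because a flagged junction uses no $N$ and records its flag once. All edges inside junctions, wires and decoders join tiles of level $j-1$. So the first two kinds of edges cost at most
\[
C^2\bigl(C_1^{-1}\epsilon^{2^{j-1}}\bigr)^2\quad\text{and}\quad C^2C_1^{-1}\epsilon^{2^{j-1}}
\]
respectively. The choice $C_1=C^2$ closes the induction.

For (e), sum over the flags of the two middle tiles and the index between them. By \eqref{split}, $\Pi=\Pi'W\Pi''$ with $\Pi',\Pi''$ nonnegative. In turn $W$ factors, with nonnegative factors, through the tensor product of the matrices of $81$ rows of four identity tiles of level $j-1$. This gives (e) with $d_j=81d_{j-1}$. Reindexing preserves (e) at lower levels.
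\end{proof}

Two consequences will be needed. The first compares a contraction with the underlying equations.

\begin{lmm}\label{few}
Take a set of tiles whose equations have a solution. Fix bits on the edges leaving the set and spins on its open legs. Let $n(a)$ be the number of solutions with the resulting boundary bits $a$. Then the contraction lies between $n(a)$ and
\[
n(a)+\max_{a'}n(a')\sum_{D\ne\emptyset}w(D),
\]
where $D$ ranges over sets of internal edges.
\end{lmm}
\begin{proof}
The term without faults is $n(a)$. For a faulty set $D$, fix all indices of the tiles touching $D$. Two ways of completing them differ by a solution of the homogeneous equations with zero boundary values. There are $\max_{a'}n(a')$ such solutions.
\end{proof}

The second allows us to cut a diagram, whatever is attached on the two sides. A {\it cable} of level $j$ is a row of $2l+8$ identity tiles of level $j$, with $l\ge d_j$. Let $X^{\mathrm f}$ be the part of its matrix in which the middle edge is faulty. Let $X^{\mathrm{cut}}$ be the matrix obtained by giving the two ends of the middle edge independent bits and summing over both.

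\begin{lmm}\label{cable}
We have $X^{\mathrm f}\le\delta X^{\mathrm{cut}}$ entrywise, where $\delta$ is random and $\ee\,\delta\le C\epsilon^{2^j}$.
\end{lmm}
\begin{proof}
Let $D$ be the maximal run of faulty edges containing the middle edge. Suppose that $D$ touches none of the first four or last four tiles. The two bits bordering $D$ can be continued without faults up to the middle edge, so these terms contribute at most $w(D)X^{\mathrm{cut}}$.

Let $X'$ be the sum of the other terms. They have more than $l$ faults. Apply Lemma \ref{rg}(e) to the first four and the last four tiles. It gives numbers $\kappa(i,i')\ge0$ such that
\[
X'(i,i')\le e^{2d_j}\kappa(i,i')X'(0,0),\qquad X^{\mathrm{cut}}(i,i')\ge e^{-2d_j}\kappa(i,i')X^{\mathrm{cut}}(0,0).
\]
Moreover $X^{\mathrm{cut}}(0,0)\ge1$ and $X'(0,0)\le\sum_{|F|>l}w(F)$. So we can take
\[
\delta:=\sum_{D}w(D)+e^{4l}\sum_{|F|>l}w(F),
\]
the first sum being over runs through the middle edge. With $y=\epsilon^{2^j}\le e^{-6}$, its mean is at most $\sum_{i\ge1}iy^i+e^{4l}2^{2l+7}y^{l+1}\le Cy$.
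\end{proof}

We turn to the second half of the proof. For a positive function $Z$ on $\ff^S$, put $\|Z\|:=\sum_aZ(a)$, let $p_s(a)$ be the probability measure proportional to $Z(a)^s$, and define
\[
\psi(s):=\log\Bigl(2^{-S}\sum_aZ(a)^s\Bigr),\qquad I(s):=s\psi'(s)-\psi(s).
\]
Then $I(s)$ is the relative entropy of $p_s$ with respect to the uniform measure. It lies in $[0,S]$, does not change when $Z$ is rescaled, and satisfies $I'(s)=s\psi''(s)\ge0$ for $s>0$.

The field will be felt through {\it sensors}. A sensor of level $j$ is a row of identity tiles of levels $0,1,\dots,j$, followed by a cable of level $j$. The first tile has an open leg, with spins $\sigma$ and $\sigma'$. To each of these spins we attach a path of $\lceil h_0^{-2}\rceil$ new sites with couplings $1$. Fix a bit $a$ on the middle edge of the cable, and consider the paths and the tiles before that edge. Let $Z(a)$ be their total weight, and $\mu^a$ the resulting law of $\sigma$.

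In the limit of no faults, $\beta\to\infty$ and $h^2\lceil h_0^{-2}\rceil\to1$, we have
\[
Z(a)\propto\cosh\bigl(y_1+(-1)^ay_2\bigr),\qquad \mu^a(\sigma)=\tanh\bigl(y_1+(-1)^ay_2\bigr),
\]
with $y_1,y_2$ independent standard Gaussians. Let $\rho$ be the mean of $I(1/2)$ in this limit. For two labels, $I(s)\le s^2\log^2(Z(0)/Z(1))/8$, so $0<\rho\le1/8$. By Lemmas \ref{rg}(c) and \ref{few}, there is an absolute $c_0\in(0,1)$ such that
\begin{gather}
\pp\Bigl(c_0\le\Bigl|\log\frac{Z(0)}{Z(1)}\Bigr|\le\frac1{c_0},\ \ |\mu^0(\sigma)-\mu^1(\sigma)|\ge c_0\Bigr)\ge0.95,\label{s1}\\
\ee I(0.4)\le\rho-c_0,\qquad \ee I(0.6)\ge\rho+c_0,\label{s2}
\end{gather}
provided that we choose $\epsilon$ small, then $h_0$ small, then $\beta_0$ large, and take $j$ large and
\[
(\beta,h)\in O:=(\beta_0,2\beta_0)\times(h_0,(1+\epsilon)h_0).
\]
Here and below, cables have $l=\lceil 2C_0\beta_0 81^j\rceil$. Fix these choices.

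We now build blocks of generations $k=1,2,\dots$. Let $\alpha\in(0,1)$ be small and $k_0$ a large integer. Put
\[
t_k:=k+k_0,\qquad N_k:=\exp\bigl((1+\alpha)^{t_k}\bigr),\qquad S_k:=t_k^{12},\qquad j_k:=\lceil 9\log_2N_k\rceil.
\]
Choose any integers $q_k\in[N_k,N_k^2]$, and put
\[
M_k:=q_k^2,\qquad m_1:=\lfloor\rho M_1/\log2\rfloor,\qquad m_k:=3M_kt_{k-1}^{10}\quad(k\ge2).
\]
The {\it inputs} of a block of generation $k$ are $M_k$ sensors of level $j_k$ and, if $k\ge2$, also $M_k$ independent blocks of generation $k-1$, called its children. The block has a {\it message} $z\in\ff^{m_k}$. Its equations say that the bits on the cables of input $i$ are
\[
a_i=A_iz+b_i,
\]
where the matrices $A_i$ and vectors $b_i$ are independent and uniformly random. They are the only randomness in the couplings. The first $S_k$ bits of $z$ form the {\it label} of the block. Each of them leaves through identity tiles of levels $j_k,\dots,j_{k+1}$ and then a cable of level $j_{k+1}$. A {\it root} is a block without outgoing cables; for a root we take the label length to be $0$. The spins $\sigma$ in the sensors of generation $1$ are called {\it marked}.

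The equations are drawn as a rectangular array of tiles of level $j_k$, whose columns carry the bits of $z$ and whose rows accumulate the sums. The children are translates of one layout, placed in a $q_k\times q_k$ array. The sensors, the equations and the connecting paths lie in corridors between them, and only the relations in the rectangular array depend on $(A_i,b_i)$. The number of paths, the sides of the tiles and the lengths of the cables are at most fixed powers of $N_k$. So corridors of width $N_k^{C_2}$ suffice, including the padding needed to align the tiles, where $C_2$ is absolute once $k_0$ is large. The side $\ell_k$ of a block therefore satisfies $\ell_k\le q_k(\ell_{k-1}+N_k^{C_2})$, with $\ell_0=0$. Fix $\alpha<1/C_2$. Since $\prod_{i<k}N_i=(N_k/N_1)^{1/\alpha}$,
\begin{equation}\label{size}
\frac{\ell_k}{q_1\cdots q_k}\le\sum_{i\ge1}N_i^{C_2}\Bigl(\frac{N_1}{N_i}\Bigr)^{1/\alpha}<\infty.
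\end{equation}
A block has $(q_1\cdots q_k)^2$ marked spins. Thus their density is bounded below.

From here until the proofs of the theorems, $C$ and $c$ are independent of $k$, $k_0$, the $q_k$ and $(\beta,h)\in O$, and $k_0$ is as large as needed. We drop the subscript $k$ from $t,S,M,m$. Note that $M\ge e^{t^{20}}$.

For a block, fix a label $a$ on the middle edges of its outgoing cables. Let $Z(a)$ be the total weight of everything before these edges, and $\mu^a$ the resulting law of the marked spins. For a root, this law is the marginal of the Gibbs measure, by Lemma \ref{rg}(a). Write $Z_i,\mu_i^a,I_i$ for the corresponding objects of input $i$. By Lemma \ref{rg}(d), the inputs are independent of each other and of the $(A_i,b_i)$, and their laws do not depend on the position of the block. For a message $z$, put
\[
Q(z):=\prod_iZ_i(A_iz+b_i),\qquad \nu^z:=\bigotimes_i\mu_i^{A_iz+b_i},
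\]
keeping only the marked spins in $\nu^z$. We write $z\in a$ if $z$ has label $a$.

\begin{lmm}\label{rec}
For all $a$ we have $Z(a)\mu^a\ge\sum_{z\in a}Q(z)\nu^z$. With probability at least $1-e^{-t}$, for all $a$,
\[
Z(a)\le\sum_{z\in a}Q(z)+e^{-M^2}\prod_i\|Z_i\|.
\]
\end{lmm}
\begin{proof}
Consider the tiles between the middle edges of the incoming and outgoing cables. Keeping only the terms with no fault on their edges gives the first claim. For the second, apply Lemma \ref{cable} to each incoming cable and then Lemma \ref{few} to these tiles. The excess over $\sum_{z\in a}Q(z)$ is at most
\[
2^m\biggl[\Bigl(1+\sum_{D\ne\emptyset}w(D)\Bigr)\prod_{\text{cables}}(1+2\delta)-1\biggr]\prod_i\|Z_i\|.
\]
There are at most $N_k^C$ edges involved, all of level at least $j_k$. So the means of $\sum w(D)$ and $\sum\delta$ are at most $N_k^C\exp(-N_k^9)$. Since $m\le M^2\le N_k^8$, Markov's inequality completes the proof.
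\end{proof}

For two laws of the marked spins of a block, let $\Delta(\nu,\nu')$ be the average of $|\nu(\sigma_x)-\nu'(\sigma_x)|$ over these spins. Put
\[
\Delta_k:=\frac{c_0}{10}-30\sum_{i=1}^kt_i^{-2}\ge\frac{c_0}{20}.
\]
Call a block of generation $k$ {\it $\zeta$-regular} if some of its labels can be designated as {\it pure} so that
\begin{enumerate}[(i)]
\item $I(\zeta-t^{-9})\le t^{10}$ and $I(\zeta+t^{-9})\ge3t^{10}$;
\item $p_s(\text{pure labels})\ge1-t^{-2}$ whenever $|s-\zeta|\le2t^{-9}$;
\item $\Delta(\mu^a,\mu^{a'})\ge\Delta_k$ for distinct pure labels $a,a'$.
\end{enumerate}
We will find numbers $\zeta_k$, with $\zeta_1\in[0.4,0.6]$ and $|\zeta_k-\zeta_{k-1}|\le t_{k-1}^{-9}$, such that
\begin{equation}\label{ind}
\pp(\text{a block of generation $k$ is $\zeta_k$-regular})\ge1-t_k^{-3}.
\end{equation}
In particular $\zeta_k\in[0.35,0.65]$. The next two lemmas form the induction step. The first says that the largest weights $Q(z)$ are spaced as in a random energy model at low temperature.

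\begin{lmm}\label{levels}
Let $k=1$, or assume \eqref{ind} for $k-1$. There are $\zeta_k$ as above and an absolute constant $B$ such that the inputs of a block or root of generation $k$ have the following properties with probability at least $1-e^{-t}$. They determine numbers $\zeta$ and $u$ with
\[
|\zeta-\zeta_k|\le M^{-1/3},\qquad e^u\ge e^{-M^2}\prod_i\|Z_i\|,
\]
and, conditionally on the inputs, the variables $Y(z):=\log Q(z)-u$ are pairwise independent and satisfy:
\begin{enumerate}[\upshape(a)]
\item $2^{m-S}\,\pp(y\le Y(z)\le y+B)$ is at most $Ce^{-\zeta y}$ for all $y$, and at least $ce^{-\zeta y}$ for $|y|\le t^{11}$;
\item with probability at least $1-e^{-t}$, all distinct $z,z'$ with $Y(z),Y(z')\ge-t$ have $\Delta(\nu^z,\nu^{z'})\ge\Delta_k+4t^{-2}$.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $\mathcal I:=\sum_iI_i$, and define $\zeta_k$ by $\ee\,\mathcal I(\zeta_k)=m\log2$. For $k=1$ there is a solution in $[0.4,0.6]$ by \eqref{s2}. For $k\ge2$, put $t':=t-1$. By (i) and \eqref{ind},
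\begin{align*}
\ee\,\mathcal I(\zeta_{k-1}-t'^{-9})&\le M(t'^{10}+t'^9+1),\\
\ee\,\mathcal I(\zeta_{k-1}+t'^{-9})&\ge3Mt'^{10}(1-t'^{-3}),
\end{align*}
and $m\log2$ lies between these bounds.

By Hoeffding's inequality, with probability at least $1-e^{-t}$ the following hold: at least $0.9M$ sensors satisfy the event in \eqref{s1}, at most $2t^{-3}M$ children are not regular, and $|\mathcal I(\zeta_k)-m\log2|\le M^{0.6}$. Fix such inputs. The sensors alone give $\mathcal I'\ge cM$ on $[0.3,0.7]$. So $\mathcal I(\zeta)=m\log2$ for some $\zeta$ within $M^{-1/3}$ of $\zeta_k$.

For distinct messages, the vectors $(A_iz+b_i)_i$ are uniform and pairwise independent. Let $\pp^*$ be the measure under which the $a_i$ are independent with laws proportional to $Z_i^\zeta$. Let $X:=\sum_i\log Z_i(a_i)$, and let $\bar X$ and $\Lambda^2$ be its mean and variance under $\pp^*$. Define $u$ by $e^{\zeta(\bar X-u)}=2^S\Lambda$. The density of the uniform measure with respect to $\pp^*$ is
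\begin{equation}\label{tilt}
e^{-\zeta(X-\bar X)-\mathcal I(\zeta)}=2^{S-m}\Lambda e^{-\zeta(X-u)}.
\end{equation}
If $p$ is a probability measure on at most $2^{t^{12}}$ points and $a$ has law $p$, then $-\log p(a)$ exceeds $t^{12}+y$ with probability at most $e^{-y}$. Hence each summand of $X$ has centered third absolute moment at most $Ct^{36}$ and mean at least $\log\|Z_i\|-Ct^{12}$. This gives $c\sqrt M\le\Lambda\le Ct^{12}\sqrt M$ and the lower bound on $e^u$.

Let $\phi$ be the characteristic function of $X-\bar X$ under $\pp^*$. Replacing the summands by Gaussians one at a time gives $|\phi(\xi)-e^{-\Lambda^2\xi^2/2}|\le CMt^{36}|\xi|^3$. The sensors give $|\phi(\xi)|\le e^{-cM\xi^2}$ for $|\xi|\le c_0$. Splitting at $|\xi|=M^{-1/2}\log M$, we get
\begin{equation}\label{fourier}
\int_{-c_0}^{c_0}|\phi(\xi)-e^{-\Lambda^2\xi^2/2}|\,d\xi\le\frac{Ct^{36}\log^4M}{M}\le\frac{M^{-1/4}}{\Lambda}.
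\end{equation}
Take $B:=4\pi/c_0$. The Beurling--Selberg construction \cite{vaaler} provides integrable functions $f_-\le1_{[0,B]}\le f_+$, with Fourier transforms supported in $[-c_0,c_0]$ and $\int f_\pm=B\pm2\pi/c_0$. By \eqref{fourier} and Fourier inversion, the mean of $f_\pm(X-y)$ differs from its Gaussian value by at most $CM^{-1/4}/\Lambda$, uniformly in $y$. Therefore $\pp^*(y\le X\le y+B)$ is at most $C/\Lambda$ for all $y$, and at least $c/\Lambda$ when $|y-\bar X|\le\Lambda$. Since $|u-\bar X|+t^{11}\le\Lambda$, (a) follows from \eqref{tilt}.

We prove (b) first for $k=1$. By Hoeffding's inequality, except with probability $2^me^{-0.18M}\le e^{-M/20}$, any two distinct messages give different bits to at least $M/5$ sensors. At least $M/10$ of these satisfy the event in \eqref{s1}, so $\Delta(\nu^z,\nu^{z'})\ge c_0/10$.

For $k\ge2$, call a message good if it gives a pure label to all but $3t^{-2}M$ children. A child that is not regular is considered to have no pure labels. By (ii) and Hoeffding's inequality, the corresponding event for $(a_i)$ fails with $\pp^*$-probability at most $e^{-2Mt^{-4}}$. By \eqref{tilt}, the expected number of messages with $Y\ge-t$ that are not good is at most $2^S\Lambda e^{t-2Mt^{-4}}$. Also, the probability that two distinct messages give equal labels to $5t^{-2}M$ or more children is at most
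\[
2^m\,2^M\,2^{-5t^{-2}Mt'^{12}}\le2^{-M}.
\]
Outside these events, distinct messages with $Y\ge-t$ give distinct pure labels to all but $11t^{-2}M$ children. By (iii), $\Delta(\nu^z,\nu^{z'})\ge(1-11t^{-2})\Delta_{k-1}\ge\Delta_k+4t^{-2}$.
\end{proof}

\begin{lmm}\label{regular}
The bound \eqref{ind} holds for every $k$.
\end{lmm}
\begin{proof}
Use induction, and condition on inputs as in Lemma \ref{levels}. Rescale $Z$ by $e^{-u}$, and put $\tilde Z(a):=\sum_{z\in a}e^{Y(z)}$. On the event of Lemma \ref{rec} we have $\tilde Z\le Z\le\tilde Z+1$. Call $a$ pure if $\tilde Z(a)\ge2t^2$ and one term of this sum is at least $(1-t^{-2}/2)\tilde Z(a)$. For the corresponding message, $Y(z)\ge0$ and $\mu^a\ge(1-t^{-2})\nu^z$. So (iii) follows from Lemma \ref{levels}(b).

By Lemma \ref{levels}(a), for $\tau\ge1$ the expected number of terms of $\tilde Z(a)$ above $\tau$ is at most $C\tau^{-\zeta}$. The expected sum of the other terms is at most $C\tau^{1-\zeta}$. Hence
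\begin{equation}\label{tail}
\pp(\tilde Z(a)>\tau)\le C\tau^{-\zeta}.
\end{equation}
If $\tau\ge2t^2$, $\tilde Z(a)\in[\tau,2\tau)$ and $a$ is not pure, then all terms are below $2\tau$ and
\[
\sum_{z\ne z'\in a}e^{Y(z)+Y(z')}\ge t^{-2}\tau^2/2.
\]
By pairwise independence, this has probability at most $Ct^2\tau^{-2\zeta}$. Put $s_0:=\zeta_k-t^{-9}/2$. Summing over dyadic $\tau$ and using Markov's inequality, we see that with probability at least $1-2t^{-4}$,
\begin{equation}\label{upper}
2^{-S}\sum_{a\text{ not pure}}(1+\tilde Z(a))^{\zeta+0.1}\le Ct^6,\qquad 2^{-S}\sum_a(1+\tilde Z(a))^{s_0}\le Ct^{13}.
\end{equation}

Next let $y\in B\zz\cap[t^9,t^{11}]$. The number of messages with $Y\in[y,y+B]$ has mean at least $c2^Se^{-\zeta y}$ and variance at most its mean. The expected number of pairs of such messages with a common label is at most $C2^Se^{-2\zeta y}$. So with probability at least $1-e^{-t}$, for each of these $y$ there are at least $c2^Se^{-\zeta y}$ labels containing such a message. For $s\ge0.3$, $\tilde Z(a)^s$ is at least $c$ times the sum of $e^{sy}$ over the values $y$ that occur for $a$. Thus
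\begin{equation}\label{lower}
e^{\psi(s)}\ge c\sum_{y\in B\zz\cap[t^9,t^{11}]}e^{(s-\zeta)y}.
\end{equation}
For $|s-\zeta_k|\le2t^{-9}$, the terms with $y\le2t^9$ give $e^{\psi(s)}\ge ct^9$. With \eqref{upper}, this proves (ii).

Finally, put $s_\pm:=\zeta_k\pm t^{-9}$. By \eqref{upper} and \eqref{lower}, we have $\psi(s_-)\ge0$, $\psi(s_0)\le C\log t$ and $\psi(s_+)\ge t^2/3$. Convexity of $\psi$ gives $I(s_-)\le Ct^9\log t\le t^{10}$. Since $I$ is increasing and $(\psi(s)/s)'=I(s)/s^2$,
\[
I(s_+)\ge ct^9\Bigl(\frac{\psi(s_+)}{s_+}-\frac{\psi(s_0)}{s_0}\Bigr)\ge ct^{11}\ge3t^{10}.
\]
This is (i). The excluded events have total probability at most $2t^{-4}+4e^{-t}\le t^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Consider a root of large generation $k$. Apply Lemma \ref{levels} with $S=0$. Choose $y=y(p)$ so large that the expected number of messages with $Y\in[-y,-y+B]$ is at least $100p$. By Chebyshev's inequality, there are at least $p$ such messages with probability at least $0.9$. The proof of \eqref{tail} applies to a root, so by Lemma \ref{rec} the total weight is at most $Ce^u$ with probability at least $0.9$. For large $k$ we have $y\le t$. Then Lemmas \ref{rec} and \ref{levels}(b) show that, with probability at least $1/2$, the law of the marked spins dominates $c_p(\nu^{z_1}+\dots+\nu^{z_p})$, where the $\nu^{z_i}$ are at mutual $\Delta$-distance at least $c_0/20$.

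It remains to place roots in the plane. For fixed $k$, the products $q_1\cdots q_k$ come within a factor $4$ of every number between $\prod_{i\le k}N_i$ and its square. These intervals overlap for large consecutive $k$, because $\alpha<1$. By \eqref{size}, for every large $i$ there is therefore a root that fits in the square $(2^i,2^{i+1}]^2$ and has at least $c4^i$ marked spins. Put one in each of these squares, and set all other couplings to zero.

For large $n$, the box $V_n$ contains a whole root with at least $c|V_n|$ marked spins, whose generation tends to infinity with $n$. This root is not coupled to anything else. Extend each $\nu^{z_i}$ to all spins of $V_n$ by the conditional law under $\mu_n$ given the marked spins of this root. The resulting measures have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The matrix $\Gamma_{xy}:=\avg{\sigma_x\sigma_y}-\avg{\sigma_x}\avg{\sigma_y}$ is positive semidefinite. Hence
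\begin{equation}\label{var}
\avg{R_{1,2}^2}-\avg{R_{1,2}}^2=\frac1{|V_n|^2}\sum_{x,y}\bigl(\Gamma_{xy}^2+2\Gamma_{xy}\avg{\sigma_x}\avg{\sigma_y}\bigr)\ge\frac1{|V_n|^2}\sum_{x,y}\Gamma_{xy}^2.
\end{equation}
On the event of Theorem \ref{many} with $p=2$, put $f_x:=\nu_1(\sigma_x)-\nu_2(\sigma_x)$. Then $\|f\|_2^2\ge c^2|V_n|$. The means of $\sum_xf_x\sigma_x$ under $\nu_1$ and $\nu_2$ differ by $\|f\|_2^2$, so $f\cdot\Gamma f\ge c_2\|f\|_2^4/2$. Thus $\Gamma$ has an eigenvalue at least $c_2c^2|V_n|/2$, and the right side of \eqref{var} is bounded below by a positive constant.

The same bound holds for each root by itself, and different roots are not coupled. So for fixed $(\beta,h)$ we may give each root the couplings that maximize the mean over $g$ of its $\sum\Gamma_{xy}^2$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stat}]
Extend $\mu_n$ by plus spins outside $V_n$, move the origin to a uniformly chosen point of $V_n$, and take a subsequential limit in law of $(J,g,\mu_n)$. The limit is translation invariant. The law of $g$, its independence from $J$ and the Gibbs property pass to the limit.

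The matrix $(\Gamma_{xy}^2)$ is the Gram matrix of vectors of norm at most one, and the right side of \eqref{var} is the squared norm of their average over $V_n$. For fixed $r$, this average is within $O(r/n)$ of the mean of the averages over translates of $V_r$. By Jensen's inequality and the previous proof, the covariances of $\mu$ satisfy $|V_r|^{-2}\sum_{x,y\in V_r}\ee\,\Gamma_{xy}^2\ge c$ for all $r$. By \eqref{var}, the expected thermal variance of the overlap in $V_r$ is at least $c$. This overlap converges almost surely as $r\to\infty$ by the ergodic theorem, and the bound passes to the limit by bounded convergence.
\end{proof}

\end{document}
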